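# A Complete Dichotomy for Finding Subtournaments

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a class $\mathcal T$ of tournaments, $\mathrm{Dec}(\mathcal T)$ asks whether a pattern $T\in\mathcal T$ occurs in a host tournament, with parameter $k=|V(T)|$. Döring, Houdaigoui, Picasarri-Arrieta, and Wellnitz [DHPW25] classified the counting version. For the decision version, they found one family of easy patterns and proved hardness for random patterns.

We classify the decision version for every recursively enumerable class. We define the *folding width* of a tournament and prove that $\mathrm{Dec}(\mathcal T)$ is fixed-parameter tractable if this width is bounded on $\mathcal T$, and W[1]-hard otherwise. The tractable side contains patterns that appear to encode the biclique problem, such as a directed triangle with two of its vertices replaced by large transitive tournaments.

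We also prove that almost every tournament of order $k$ is at least as hard to find as a $\lfloor k/2\rfloor$-clique. Under ETH, this raises the known lower bound from $n^{\Omega(k/\log k)}$ to the optimal $n^{\Omega(k)}$.

## 1 Introduction

A basic goal in the study of pattern detection is to read off the complexity of the problem from the shape of the pattern. For induced subgraphs of arbitrary graphs, the answer is uniform: every infinite recursively enumerable class of patterns is W[1]-hard [CTW08].

Tournaments behave differently. A reduction cannot delete an arc, it can only reverse it, and reversed arcs create unintended copies of the pattern. Some patterns cannot be avoided at all, since every tournament of order $2^{k-1}$ contains the transitive tournament $\mathrm{TT}_k$ [EM64]. This leads to the question we answer.

*Which tournaments can be found efficiently inside other tournaments?*

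> **Problem $\mathrm{Dec}(\mathcal T)$**
> **Input:** A tournament $T\in\mathcal T$ and a tournament $G$ of order $n$.
> **Output:** Whether $G$ has a subtournament isomorphic to $T$.
> **Parameter:** $k=|V(T)|$.

It is shown in [DHPW25] that *counting* copies is hard for every infinite recursively enumerable class. For $\mathrm{Dec}(\mathcal T)$, that paper treats two extremes. The problem is FPT if all but a bounded number of vertices of each pattern form a transitive module. It is hard for patterns with a strong rigidity property, which random tournaments have.

Our classification uses the following notions. Write $A\Rightarrow B$ if all arcs between $A$ and $B$ go from $A$ to $B$. A *module* is a set $A$ such that every vertex $v\notin A$ satisfies $v\Rightarrow A$ or $A\Rightarrow v$. A *block* is a maximal transitive module. The blocks partition $V(T)$, and $b(T)$ denotes their number.

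**Definition 1.1 (Foldings and folding width).** Let $F$ be a graph whose vertices are the blocks of $T$. An *$F$-folding* is a map $\varphi$ from $V(T)$ to the set of blocks such that, for all blocks $A\ne B$:

- **(F1)** $\varphi^{-1}(A)$ is transitive;
- **(F2)** if $A$ is isolated in $F$, then $|\varphi^{-1}(A)|\le |A|$;
- **(F3)** if $A\Rightarrow B$ and $AB\notin E(F)$, then $\varphi^{-1}(A)\Rightarrow\varphi^{-1}(B)$.

An arc $u\to v$ is *marked* if $\varphi(u)\varphi(v)\in E(F)$ and $\varphi(u)\Rightarrow\varphi(v)$. A *cover* of $\varphi$ is a vertex set that meets all marked arcs. Let $\rho(T,F)$ be the smallest size of a cover of an $F$-folding, and let $\rho(T)=\max_F\rho(T,F)$. The *folding width* of $T$ is
$$\mathrm{fw}(T)=\max\{b(T),\rho(T)\}.$$

Sending each vertex to its own block is always an $F$-folding, so these numbers are well defined and computable. Informally, an adversary reverses the arcs between the pairs of blocks in $F$. We may then enlarge the affected blocks at will. The number $\rho(T,F)$ says at how many vertices we must restore arcs to obtain some copy of $T$ again.

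**Main Theorem 1 (Dichotomy for $\mathrm{Dec}(\mathcal T)$).** *Let $\mathcal T$ be a recursively enumerable class of tournaments. Then $\mathrm{Dec}(\mathcal T)$ is FPT if $\mathcal T$ has bounded folding width, and W[1]-hard otherwise.*

The class need not be closed under taking subtournaments. The algorithm and all reductions are deterministic. To illustrate the criterion, let $C_3[p,q,r]$ be the directed triangle with its vertices replaced by $\mathrm{TT}_p,\mathrm{TT}_q,\mathrm{TT}_r$. The *dichromatic number* $\chi(T)$ is the least number of transitive sets that partition $V(T)$.

**Corollary 1.2 (Examples on both sides).**

1. *A recursively enumerable class is W[1]-hard if its number of blocks or its feedback vertex number is unbounded. In particular, it is W[1]-hard if its number of non-isomorphic members of order $k$ is not polynomially bounded.*
2. *For fixed $c$, the class $\{C_3[c,p,q]:p,q\ge1\}$ is FPT. The class $\{C_3[p,p,p]:p\ge1\}$ is W[1]-hard.*
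3. *The class of transitive tournaments with one arc reversed is FPT.*
4. *Fix a strongly connected tournament $S$ of order at least 3. The class $\{\mathrm{TT}_p\Rightarrow S\Rightarrow \mathrm{TT}_p:p\ge1\}$, where the first part also dominates the last, is FPT if $\chi(S)\le2$ and W[1]-hard otherwise.*

Item 3 includes the example given in [DHPW25] of nearly transitive patterns that their algorithm does not cover.

Our second result concerns the exponent for typical patterns. The previous reduction started from cliques of size $\lfloor k/(9\log k)\rfloor$ [DHPW25].

**Main Theorem 2 (Tight bounds for almost all patterns).** *With probability $1-o(1)$, a uniformly random tournament $T$ of order $k$ has the following property. If $\mathrm{Dec}(\{T\})$ is solvable in time $O(n^\gamma)$ with $\gamma\ge2$, then so is $\lfloor k/2\rfloor$-Clique. Hence, under ETH, finding $T$ requires time $n^{\Omega(k)}$.*

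### 1.1 Related Work

Yuster [Yus25] showed that four-vertex patterns can be found in time $O(n^2)$ and proved lower bounds for counting random patterns. When the *host* is restricted to a hereditary class, twin-width determines the complexity of first-order model checking in tournaments [GT22]. Permutations are another setting with unavoidable patterns, and there detection is FPT for the class of all patterns [GM14]. Blocks were used in [BBM07, BP10] to characterize hereditary classes of tournaments with polynomial growth.

Our lower bounds use Grohe's theorem on homomorphisms [Gro07] and Lin's gap theorem for bicliques [Lin18]. Encoding non-edges by reversed arcs comes from [Yus25, DHPW25]. Excluding unintended copies through a minimum cover of the pattern is an idea used for graphs in [DVV19]. Random bipartite gadgets also appear in hardness proofs for coloring tournaments [CGK+26].

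Our algorithm branches in the spirit of the container method [KW82], and its analysis uses the convexity step of dependent random choice [FS11]. A related result covers all bicliques of a bipartite graph of bounded VC-dimension by polynomially many dense subgraphs [BCM+26].

## 2 Technical Overview

**Patterns of bounded width.** The algorithm keeps a set of candidates for each block and branches on whether a candidate is used. It measures progress by counting homomorphisms from one fixed Ramsey graph $H$ into the candidate sets. If no candidate reduces these counts enough, then most homomorphisms are flexible at every vertex. Ramsey's theorem then finds a part of $H$ whose non-edges are oriented uniformly by the host. These orientations define a graph $F$, and an $F$-folding with a small cover tells us how to assemble $T$. The resulting copy need not respect the candidate sets.

**Patterns with many blocks.** We use three measures $\chi(T)\le\mu(T)\le b(T)$, each the size of a smallest partition of a certain kind. Consider the first one that is unbounded on $\mathcal T$. If it is $\chi$, we reduce from a homomorphism problem. Otherwise, we build the host over an optimal partition, and minimality forces a copy of $T$ to use nearly all parts. Violated constraints are given a pseudorandom orientation. A copy of $T$ cannot contain much of this orientation, because the preceding measure is bounded.

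**Patterns with few blocks.** We plant an instance of Lin's biclique problem on the marked arcs of a folding. A no-instance may still produce a copy of $T$. However, that copy is itself a folding, in which certain degrees have dropped by a constant factor at a constant additive cost. After logarithmically many such steps we would beat the optimal cover. So some step is impossible, and at that step the reduction is sound.

## 3 Preliminaries

We write $[m]=\{1,\dots,m\}$, and $\log$ has base 2.

**Tournaments.** A directed triangle cannot have exactly two vertices in a module. Hence the union of two intersecting transitive modules is a transitive module. It follows that the blocks partition $V(T)$, and that every partition into transitive modules has at least $b(T)$ parts. Distinct blocks satisfy $A\Rightarrow B$ or $B\Rightarrow A$.

An *alternating cycle* between disjoint sets $X,Y$ is a cycle $x\to y\to x'\to y'\to x$ with $x,x'\in X$ and $y,y'\in Y$. A *chain partition* is a partition into transitive sets with no alternating cycle between any two parts. Let $\mu(T)$ be the least number of parts of a chain partition.

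**Ramsey-type tools.** An *ordered labeled graph* is a finite graph with a linear order and a fixed finite list of unary predicates. Copies are induced and preserve the order and the predicates.

**Theorem 3.1 ([NR77, AH78]).** *For all ordered labeled graphs $S,U$, there is an ordered labeled graph $H$ such that every 2-coloring of the copies of $S$ in $H$ is constant inside some copy of $U$.*

**Theorem 3.2 ([Erd64]).** *Given $h,t$ and $\varepsilon>0$, one can compute $m$ with the following property. If $r\le h$ and $|L_1|,\dots,|L_r|\ge m$, then every subset of $L_1\times\dots\times L_r$ of density at least $\varepsilon$ contains a product $L_1'\times\dots\times L_r'$ with all $|L_i'|=t$.*

Unequal sizes reduce to equal sizes by passing to random $m$-subsets.

**Parameterized complexity.** As in [DHPW25], W[1]-hardness refers to parameterized Turing reductions from Clique. We write $(G_0,\kappa)$ for an instance of Clique. Under ETH, $\kappa$-Clique requires time $n^{\Omega(\kappa)}$ [CHKX06].

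**Theorem 3.3 ([Gro07]).** *Let $\mathcal B$ be a recursively enumerable class of graphs whose cores have unbounded treewidth. Deciding whether $B\in\mathcal B$ has a homomorphism to a given graph is W[1]-hard with parameter $|V(B)|$.*

**Theorem 3.4 ([Lin18]).** *Let $\kappa\equiv5\pmod 6$, $s=\binom\kappa2$, and $\ell=(\kappa+1)!$. Given a graph $G_0$ whose order $n$ exceeds a computable function of $\kappa$, one can construct in polynomial time a bipartite graph $\Lambda$ with sides $L,R$ such that:*

- *if $G_0$ has a $\kappa$-clique, then some $s$ vertices of $L$ have at least $n^{6/(\kappa+1)}$ common neighbors;*
- *otherwise, any $s$ vertices of $L$ have at most $\ell$ common neighbors.*

We also use perfect hash families [AYZ95]. In time $f(s)|X|^{O(1)}$, one can list maps $X\to[s]$ such that each $s$-subset of $X$ is mapped bijectively by one of them.

## 4 Finding Tournaments of Bounded Folding Width

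**Theorem 4.1 (Bounded width is easy).** *For every $d$, there are a constant $\gamma$ and a computable function $f$ such that patterns with $\mathrm{fw}(T)\le d$ can be detected in time $f(k)\,n^{\gamma}$.*

### 4.1 A Ramsey Graph

A *$d$-sample* is a graph $P$ with at most $2d$ vertices, partitioned into independent sets $P_1,\dots,P_d$. Each $P_i$ is linearly ordered and may be empty.

**Lemma 4.2 (Uniformly oriented samples).** *There is a graph $H$, partitioned into nonempty independent sets $H_1,\dots,H_d$, with the following property. For every tournament $Q$ on $V(H)$, there is a tournament $Q_0$ on $[d]$ such that every $d$-sample $P$ has an induced embedding $\eta$ into $H$ with $\eta(P_i)\subseteq H_i$ and:*

1. *$\eta(u)\to\eta(v)$ in $Q$ whenever $u<v$ in some $P_i$;*
2. *$\eta(u)\to\eta(v)$ in $Q$ whenever $u\in P_i$ and $v\in P_j$ are non-adjacent and $i\to j$ in $Q_0$.*

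*Proof.* Let $U$ be the disjoint union of all $d$-samples up to isomorphism, with each vertex labeled by its class. Order $U$ first by label, and within each label by extending the given orders.

Apply Theorem 3.1 successively to the non-adjacent ordered pairs with labels $i\le j$. From the resulting graph, delete the vertices that do not have exactly one label and the edges between vertices with equal labels. This destroys no copy of $U$. Call the result $H$.

Given $Q$, color each pair $u<v$ by whether $u\to v$. In some copy of $U$, the color of a non-adjacent pair depends only on its labels. Pairs with distinct labels define $Q_0$. On each class of this copy, $Q$ either follows the order or reverses it. Given $P$, reverse its order on the classes of the second kind, and take the corresponding sample in $U$. ∎

Fix this $H$ and put $h=|V(H)|$, $\delta=1/(2h)$, and $\varepsilon=2^{-h^2-1}$. These depend only on $d$. Let $m\ge h$ be as in Theorem 3.2 for $h$, $t=2^k$, and $\varepsilon$. Put $M=(4hm)^2$.

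### 4.2 Dense States Contain the Pattern

Let $A_1,\dots,A_b$ be the blocks of $T$, where $b\le d$. We consider candidate sets $V_1,\dots,V_b\subseteq V(G)$, which may overlap. For $i\neq j$, candidates $x\in V_i$ and $y\in V_j$ *fit* if $x\neq y$ and the arc between them is directed like the arcs between $A_i$ and $A_j$.

A *state* consists of candidate sets and a set $I\subseteq[b]$ of *active* indices. For $j\notin I$, we require that $V_j$ is transitive, that $|V_j|=|A_j|$, and that every vertex of $V_j$ fits every vertex of every other $V_i$. A *solution* of the state consists of transitive sets $B_i\subseteq V_i$ with $|B_i|=|A_i|$ such that vertices from different sets fit.

For $J\subseteq I$, a *$J$-map* sends $H_i$ into $V_i$ for each $i\in J$, so that adjacent vertices receive fitting values. Let $Z_J$ be the number of $J$-maps, with $Z_\emptyset=1$. For $j\in I\setminus J$ and $y\in V_j$, let $Z_J(j,y)$ count the $J$-maps all of whose values fit $y$. The state is *dense* if $|V_j|\ge M$ for all $j\in I$ and
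$$Z_J(j,y)\ge |V_j|^{-\delta}Z_J\qquad\text{for all such }J,j,y.\tag{1}$$

**Lemma 4.3 (Dense states).** *If $\mathrm{fw}(T)\le d$ and $G$ has a dense state, then $G$ contains $T$.*

*Proof.* This is clear if $I=\emptyset$. Otherwise, let $i_1,\dots,i_r$ list $I$ by non-increasing size of the candidate sets. To lighten notation we write $j$ for $i_j$. Put $n_j=|V_j|$ and $h_j=|H_j|$.

*Step 1: Most maps are flexible.* For a $[j-1]$-map $f$, let $e(f)$ be the number of vertices of $V_j$ that fit all its values. By (1), the average of $e(f)$ is at least $n_j^{1-\delta}$. Convexity gives
$$Z_{[j]}\ge\sum_f e(f)^{h_j}\ge Z_{[j-1]}\,n_j^{(1-\delta)h_j}.$$
In particular, all these numbers are positive. Since $n_i\le n_j$ for $i\ge j$ and $\delta h=1/2$, we get
$$Z_I\ge n_j^{-1/2}\,Z_{[j-1]}\prod_{i\ge j}n_i^{h_i}.\tag{2}$$

For an $I$-map $f$ and $v\in H_j$, let $L_v(f)$ be the set of vertices of $V_j$ that fit the values of all neighbors of $v$. Call $f$ *bad at $v$* if $|L_v(f)|<m$ or $f(v)=f(w)$ for some $w\ne v$.

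Once all other values are fixed, at most $m+h\le2m$ choices of $f(v)$ give an $I$-map that is bad at $v$. So the number of such maps is at most
$$\frac{2m}{n_j}\,Z_{[j-1]}\prod_{i\ge j}n_i^{h_i}\le\frac{2m}{\sqrt{n_j}}\,Z_I\le\frac{Z_I}{2h},$$
by (2). Hence at least half of the $I$-maps are *good*, meaning bad nowhere.

Good maps are injective, so each pulls $G$ back to a tournament on its domain. Some tournament $Q$ is the pullback under at least $\varepsilon Z_I$ good maps.

*Step 2: Choosing a folding.* Extend $Q$ arbitrarily to $V(H)$ and take $Q_0$ from Lemma 4.2. Let $F$ join $A_i$ and $A_j$ when $i,j\in I$ and $Q_0$ orients $ij$ opposite to $T$. Take an $F$-folding $\varphi$ with a cover $C$ of size at most $d$.

Let $W$ be the set of vertices that $\varphi$ sends to active blocks. Form $S$ by choosing one vertex of $W\setminus C$ from each block that meets $W\setminus C$. Let $P$ be the graph on $(C\cap W)\cup S$ whose edges are the marked arcs. Its classes $P_i=V(P)\cap\varphi^{-1}(A_i)$ are transitive, and we order them accordingly. Then $P$ is a $d$-sample in which $S$ is independent. Let $\eta$ be its embedding from Lemma 4.2.

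We claim that $\eta$ embeds $T[V(P)]$ into $Q$. Consider an arc $u\to v$ with $u\in P_i$ and $v\in P_j$.

- If $i=j$, item 1 of the lemma applies.
- If the arc is marked, then $A_i\Rightarrow A_j$ and $\eta(u)\eta(v)\in E(H)$. The ends of an edge receive fitting values, so $\eta(u)\to\eta(v)$ in $Q$.
- Otherwise, either $A_iA_j\notin E(F)$ and $A_i\Rightarrow A_j$ by (F3), or $A_iA_j\in E(F)$ and $A_j\Rightarrow A_i$. In both cases $i\to j$ in $Q_0$, and item 2 applies.

*Step 3: Expanding the sample.* Group the $I$-maps by their values outside $\eta(S)$. Since $\eta(S)$ is independent, each group is a full product $\prod_{u\in S}L_{\eta(u)}$. In some group, the good maps with pullback $Q$ have density at least $\varepsilon$. This group contains a good map, so its factors have size at least $m$.

Theorem 3.2 gives a product with sides of size $2^k$ consisting of good maps with pullback $Q$. Shrink each side to a transitive set of size $k$. We have now found in $G$ the tournament $T[V(P)]$ with every $u\in S$ replaced by $\mathrm{TT}_k$. The vertices arising from $P_i$ lie in $V_i$.

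For $j\notin I$, the block $A_j$ is isolated in $F$. By (F1) and (F2), we can embed $\varphi^{-1}(A_j)$ into $V_j$. By (F3) and the definition of a state, all arcs to the other chosen vertices have the right direction.

Every block of $T$ either contains a vertex of $S$ or lies in $(C\cap W)\cup(V(T)\setminus W)$. Blocks of the second kind are already embedded. We embed each block of the first kind entirely into the copy of $\mathrm{TT}_k$ that replaces its vertex in $S$. Since blocks are transitive modules, this gives a copy of $T$. ∎

### 4.3 The Algorithm

*Proof of Theorem 4.1.* Start with $I=[b]$ and $V_i=V(G)$ for all $i$. On a state, apply the first applicable rule. Accept if any recursive call accepts.

1. If $Z_J=0$ for some $J\subseteq I$, reject.
2. If $|V_j|<M$ for some $j\in I$, branch over all transitive $B\subseteq V_j$ of size $|A_j|$. Set $V_j=B$, remove $j$ from $I$, and keep only those active candidates that fit all of $B$.
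3. If the state is dense, accept.
4. Take $J,j,y$ violating (1) and make two calls. In call (a), keep in each active $V_i$ with $i\ne j$ only the vertices that fit $y$. In call (b), delete $y$ from $V_j$.

Acceptance is correct by Lemma 4.3. Conversely, suppose that a state has a solution. Then Rule 1 does not apply, since we may map all of $H_i$ to one vertex of $B_i$. Under Rules 2 and 4, the solution survives in some branch. Every call decreases $|I|+\sum_i|V_i|$, so the algorithm accepts.

For the running time, let $\Phi=\prod_{J\subseteq I}Z_J\le n^{h2^d}$. This potential never increases along the recursion, and call (a) divides it by at least $|V_j|^\delta$.

A *phase* is a maximal sequence of states linked by calls (b). Ignore phases whose first state is rejected by Rule 1. We claim that a phase starting with $r$ active indices and potential $\Phi$ leads to at most
$$X=2^{(M+2)r}\,\Phi^{2/\delta}$$
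phases, itself included.

This is clear for $r=0$. For $r>0$, note that each pair $(j,|V_j|)$ occurs in at most one application of Rule 4 within the phase. By induction, its calls (a) therefore contribute at most $d\sum_{t\ge M}Xt^{-2}\le X/2$ phases. A final application of Rule 2 contributes at most $2^M\cdot2^{-(M+2)}X=X/4$. The phase itself contributes $1\le X/4$. This proves the claim.

A phase has at most $dn+1$ states and makes at most $dn+2^M$ further calls. Each state is processed by enumerating its $J$-maps. The total time is $f(k)\,n^{O(h^22^d)}$. ∎

The exponent comes from Ramsey's theorem and is very large. We have not tried to optimize it.

## 5 Hardness for Tournaments with Many Blocks

Throughout this section, $\mathcal T$ is recursively enumerable.

**Theorem 5.1 (Many blocks are hard).** *If $b$ is unbounded on $\mathcal T$, then $\mathrm{Dec}(\mathcal T)$ is W[1]-hard.*

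This follows from Lemmas 5.2, 5.4, and 5.5, according to which of $\chi,\mu,b$ is the first to be unbounded.

### 5.1 Large Dichromatic Number

**Lemma 5.2.** *If $\chi$ is unbounded on $\mathcal T$, then $\mathrm{Dec}(\mathcal T)$ is W[1]-hard.*

*Proof.* The *backedge graph* of a tournament under a linear order has an edge $uv$ whenever $u<v$ and $v\to u$. Its independent sets are transitive.

For each $T$, compute a backedge graph $B_T$ that is minimal in the homomorphism preorder. That is, if a backedge graph $B'$ of $T$ maps to $B_T$, then $B_T$ maps to $B'$. The core of $B_T$ has chromatic number at least $\chi(T)$, and hence treewidth at least $\chi(T)-1$. So Theorem 3.3 applies to $\{B_T:T\in\mathcal T\}$.

Given $B_T$ and a graph $G_0$, find $T$ by enumeration. Order $V(T)\times V(G_0)$ lexicographically, using the order that defines $B_T$. Let $G$ be the tournament whose backedge graph is the product $B_T\times G_0$. Here $(u,x)$ and $(v,y)$ are adjacent when $uv\in E(B_T)$ and $xy\in E(G_0)$.

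If $f\colon B_T\to G_0$ is a homomorphism, then the vertices $(v,f(v))$ induce $T$. Conversely, a copy of $T$ in $G$ inherits an order whose backedge graph $B'$ maps to both $B_T$ and $G_0$. By minimality, $B_T$ maps to $B'$, and thus to $G_0$. ∎

### 5.2 Lifts and Pseudorandom Orientations

A *key system* has variables $1,\dots,K$, finite linearly ordered domains $D_i$, and maps $f_{ij}\colon D_i\to\mathbb N$ for all $i,j\in[K]$. Each $f_{ii}$ is strictly increasing. When we compare values $z\in D_i$ and $z'\in D_j$, their *keys* are $f_{ij}(z)$ and $f_{ji}(z')$. The values *agree* if these keys are equal. A *solution* is a choice of pairwise agreeing values, one for each variable.

Let $X_1,\dots,X_N$ partition $V(T)$ into transitive sets. Fix $g\colon[N]\to[K]$ taking each value at least $\lfloor N/K\rfloor$ times. *Fiber $p$* is the set $X_p\times D_{g(p)}$. It belongs to the variable $g(p)$, and its vertex $(x,z)$ has *value* $z$.

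A *lift* is a tournament on the union of the fibers with two properties.

- Each fiber is transitive, ordered first by value and then as in $T$.
- If $(x,z)$ and $(x',z')$ lie in different fibers and their values agree, their arc is directed as between $x$ and $x'$.

If the key system has a solution $(z_i)$, then $\bigcup_p X_p\times\{z_{g(p)}\}$ induces $T$ in every lift. We orient the remaining arcs using the next lemma.

**Lemma 5.3 (Pseudorandom templates).** *Let $N\ge2$ and $\ell=2\lceil25\log N\rceil$. There are a graph $\Gamma$ and a tournament $\Theta$ on $[N]$ such that, for all disjoint $\ell$-sets $U,W$:*

- *some $u,u'\in U$ and $w,w'\in W$ satisfy $uw,u'w'\in E(\Gamma)$ and $uw',u'w\notin E(\Gamma)$;*
- *$\Theta$ has an alternating cycle between $U$ and $W$.*

*Proof.* Choose either object uniformly at random. Split $U$ and $W$ into pairs. Each of the $\ell^2/4$ resulting quadruples works independently with probability $1/8$. So the probability of failure is at most $N^{2\ell}(7/8)^{\ell^2/4}<1$. ∎

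In our reductions, $N$ depends only on the parameter, so we find $\Gamma$ and $\Theta$ by exhaustive search.

### 5.3 Large Chain Partitions

**Lemma 5.4.** *If $\chi\le c$ on $\mathcal T$ and $\mu$ is unbounded, then $\mathrm{Dec}(\mathcal T)$ is W[1]-hard.*

*Proof.* Let $(G_0,\kappa)$ be an instance of Clique with $\kappa\ge2c$. Introduce a variable for each $2c$-subset $S\subseteq[\kappa]$. Its values are the maps $S\to V(G_0)$ that send distinct elements to adjacent vertices. The keys between $S$ and $S'$ encode the restrictions to $S\cap S'$. Domains have size at most $|V(G_0)|^{2c}$, and a $\kappa$-clique gives a solution.

Find $T\in\mathcal T$ such that $N=\mu(T)$ satisfies $\lfloor N/K\rfloor\ge3c\ell$, with $\ell$ as in Lemma 5.3. Build a lift $G$ over an optimal chain partition. For disagreeing vertices in fibers $p\ne q$, direct the arc from the smaller key to the larger if $pq\in E(\Gamma)$, and the other way if not.

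The fibers form a chain partition of $G$. Indeed, between two fixed fibers, the key either never decreases along an arc or never increases. An alternating cycle would therefore have constant key, and would project to an alternating cycle between two parts of $T$.

Suppose that $G$ contains a copy $T'$ of $T$. Since $\mu(T')=N$, the copy meets every fiber. Choose one vertex of $T'$ in each fiber, and color $T'$ with $c$ transitive colors. We use the following fact.

$(*)$ There are no two disjoint sets of $\ell$ chosen vertices, all of one color and each set belonging to a single variable, such that all keys in the first set are smaller than all keys in the second.

Otherwise, the four indices from Lemma 5.3 would give a monochromatic cycle $u\to w\to u'\to w'\to u$.

Give each variable $i$ a color that occurs on at least $3\ell$ of its chosen vertices. Sort those vertices by value. By $(*)$, the $\ell$-th smallest and the $\ell$-th largest have the same value $z_i$. So at least $\ell$ of them have value $z_i$. Applying $(*)$ again, $z_i$ and $z_j$ agree whenever $i$ and $j$ have the same color.

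For some color, the sets $S$ of that color cover all pairs in $[\kappa]$. If not, choose an uncovered pair for each color. A $2c$-set containing all these pairs could then have no color. The values of the covering color agree, so they combine to a map $[\kappa]\to V(G_0)$ that sends every pair to an edge. Its image is a $\kappa$-clique. ∎

### 5.4 Small Chain Partitions and Many Blocks

**Lemma 5.5.** *If $\mu\le c$ on $\mathcal T$ and $b$ is unbounded, then $\mathrm{Dec}(\mathcal T)$ is W[1]-hard.*

*Proof.* Given $(G_0,\kappa)$, introduce a variable for each ordered pair $(a,a')$ of distinct elements of $[\kappa]$. Its domain consists of the ordered pairs of adjacent vertices of $G_0$, in lexicographic order. Choose the keys between distinct variables as follows.

- Values of $(a,a')$ and $(a,a'')$ agree when their first entries are equal.
- Values of $(a,a')$ and $(a',a)$ agree when they are reverses of each other.
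- For all other pairs of variables, all keys are $0$.

Solutions correspond to labeled $\kappa$-cliques. Moreover, every preimage $f_{ij}^{-1}(t)$ is an interval of $D_i$.

For $N\geq 2$, take $\ell$ from Lemma 5.3 and put $\lambda=c\ell$ and $e=3\lambda K$. Since $e=O(\log N)$ for fixed $c$ and $K$, we can find $T\in\mathcal T$ such that $N=b(T)$ satisfies
$$\lfloor N/K\rfloor>e\,(1+2K+2c^2e).\tag{3}$$
Build a lift $G$ over the blocks of $T$. For disagreeing vertices in fibers $p\ne q$, direct the arc as $\Theta$ directs $pq$.

Suppose that $G$ contains a copy $T'$ of $T$. Fix a chain partition of $T'$ with at most $c$ parts. We use the following fact.

$(**)$ There are no two disjoint sets of $\lambda$ fibers, with a vertex of $T'$ chosen in each fiber, such that every vertex chosen from the first set disagrees with every vertex chosen from the second.

Otherwise, $\ell$ of the vertices on each side would lie in a single part of the chain partition. Lemma 5.3 would then give an alternating cycle between two parts, or a cycle inside one part.

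*Step 1: Decoding values.* Call a variable *heavy* if $T'$ meets at least $3\lambda$ of its fibers. For a heavy variable $i$, choose a vertex of $T'$ in each of these fibers. Some value $z_i$ is chosen at least $\lambda$ times. Otherwise, we could collect whole value classes into a set of between $\lambda$ and $2\lambda$ fibers, and this set and the remaining fibers would contradict $(**)$.

Fix $\lambda$ fibers whose chosen vertex has value $z_i$. By $(**)$, fewer than $\lambda$ other fibers of $i$ contain any vertex of $T'$ with a different value. Call the fibers of both kinds *exceptional*. For a variable that is not heavy, call all its fibers that meet $T'$ exceptional. There are at most $e$ exceptional fibers in total.

By $(**)$, the values $z_i$ of the heavy variables agree pairwise. It therefore suffices to show that all variables are heavy.

*Step 2: Counting blocks.* Suppose that some variable is not heavy. Then $T'$ meets at most $N-\lfloor N/K\rfloor$ non-exceptional fibers. It uses a single value in each of them, so each such intersection is a transitive module of $T'$.

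Now let $p$ be an exceptional fiber. A *cut* is a pair of consecutive vertices of $T'$ in this fiber that are distinguished by some vertex $w$ of $T'$ in another fiber $q$. This requires that $T$ and $\Theta$ orient $pq$ differently. The vertices of fiber $p$ that agree with $w$ form an interval. So $w$ causes at most two cuts, whose positions are determined by $g(q)$ and the key of $w$. In particular, the non-exceptional fibers together cause at most $2K$ cuts.

Consider an exceptional fiber $q$ for which $T$ and $\Theta$ orient $pq$ differently. Only keys that occur in $T'$ in both fibers cause cuts. There are at most $c^2$ such keys. To see this, choose for each of them an agreeing pair $(u,w)$ of vertices of $T'$ in fibers $p$ and $q$. With more than $c^2$ keys, two pairs $(u,w),(u',w')$ would have $u,u'$ in one part of the chain partition and $w,w'$ in one part. The pairs $uw,u'w'$ follow $T$, while $uw',u'w$ follow $\Theta$. These four arcs form a cycle that a chain partition does not allow.

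Fiber $p$ thus has at most $2K+2c^2e$ cuts, and the segments between cuts are transitive modules of $T'$. Altogether,
$$N=b(T')\le N-\lfloor N/K\rfloor+e(1+2K+2c^2e),$$
which contradicts (3). ∎

## 6 Hardness for Tournaments with Few Blocks via Bicliques

**Theorem 6.1 (Large covers are hard).** *Let $\mathcal T$ be recursively enumerable, with at most $b$ blocks in each member. If $\rho$ is unbounded on $\mathcal T$, then $\mathrm{Dec}(\mathcal T)$ is W[1]-hard.*

*Proof.* Let $(G_0,\kappa)$ be an instance of Clique. By adding universal vertices, we may assume $\kappa\equiv5\pmod6$. Take $s$ and $\ell$ from Theorem 3.4. Find $T\in\mathcal T$ and $F$ such that $\tau=\rho(T,F)$ is positive and every integer $a\ge\tau/b$ satisfies
$$a>2b\ell\lceil s\ln a\rceil+2b(1+s^2b).\tag{4}$$

Take an $F$-folding $\varphi_0$ with a cover $C$ of size $\tau$. Fix a block $A$ for which $a:=|C\cap\varphi_0^{-1}(A)|\ge\tau/b$. Every vertex of $C$ meets a marked arc, so $A$ is not isolated in $F$.

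*Step 1: Choosing the folding.* A *configuration* is a triple $(\varphi,X,Z)$ in which $\varphi$ is an $F$-folding, $X\subseteq\varphi^{-1}(A)\setminus Z$, and $X\cup Z$ is a cover of $\varphi$. For a configuration, put
$$Y=\{y\notin Z:\varphi(y)A\in E(F)\}.$$
For $y\in Y$, let $N(y)$ be the set of vertices of $X$ joined to $y$ by a marked arc.

If $A\Rightarrow\varphi(y)$, then $N(y)$ consists of all in-neighbors of $y$ in $X$. Otherwise it consists of all out-neighbors of $y$ in $X$. Since blocks are transitive modules, this has two consequences.

- **(N1)** For each block $B$, the set $N(y)\cap B$ is an interval of the transitive order on $X\cap B$.
- **(N2)** The set $Y$ splits into at most $2b$ *groups*, in each of which the sets $N(y)$ are nested. The group of $y$ is determined by the block containing $y$ and by whether $A\Rightarrow\varphi(y)$.

Put $\Delta_j=(1-1/s)^ja+s^2b$. A configuration has *level $j$* if
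$$|Z|\le\tau-a+2b\ell j\qquad\text{and}\qquad|N(y)|\le\Delta_j\ \text{ for all }y\in Y.$$
A configuration of level 0 exists: take $\varphi_0$, $X=C\cap\varphi_0^{-1}(A)$, and $Z=C\setminus X$.

No configuration has level $j^*=\lceil s\ln a\rceil$. Indeed, $\Delta_{j^*}\le1+s^2b$. By (N2), the set $Z\cup\bigcup_{y\in Y}N(y)$ would be a cover of size at most $|Z|+2b\Delta_{j^*}$. By (4), this is less than $\tau$.

By exhaustive search, we therefore find $j$ and a configuration $(\varphi,X,Z)$ of level $j$ such that **no configuration has level $j+1$**. Everything so far depends only on $\kappa$.

*Step 2: The hosts.* Define $\sigma\colon X\to[s]$ by assigning the colors cyclically along $X\cap B$, separately for each block $B$. By (N1),
$$|N(y)\cap\sigma^{-1}(t)|\le\Delta_j/s+b\qquad(y\in Y,\ t\in[s]).\tag{5}$$

If $G_0$ is too small for Theorem 3.4, or if $|V(G_0)|^{6/(\kappa+1)}<|V(T)|$, solve the instance by brute force. Otherwise construct $\Lambda$ with sides $L,R$. For each pair of maps $\alpha\colon L\to[s]$ and $\beta\colon R\to Y$ from perfect hash families, build a tournament $G$ from $T$ as follows.

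- Replace each $x\in X$ by the transitive set $\{(x,l):l\in L,\ \alpha(l)=\sigma(x)\}$.
- Replace each $y\in Y$ by the transitive set $\{(y,r):r\in R,\ \beta(r)=y\}$.
- *Reverse* the arc between $(x,l)$ and $(y,r)$ if $x\in N(y)$ and $lr\notin E(\Lambda)$.

We accept if one of these hosts contains $T$.

If $G_0$ has a $\kappa$-clique, then some $s$ vertices of $L$ have $|Y|$ common neighbors. Some $\alpha$ and $\beta$ are bijective on these two sets. The corresponding vertices of $G$, together with the unreplaced ones, span no reversed arc and induce $T$.

*Step 3: Soundness.* Suppose that $G_0$ has no $\kappa$-clique, but $\iota$ embeds $T$ into one of the hosts. Let $\psi\colon V(T)\to V(T)$ be $\iota$ followed by the natural projection. Put
$$\varphi'=\varphi\circ\psi,\qquad X'=\psi^{-1}(X),\qquad Z'=\psi^{-1}(Z).$$

Reversed arcs lie only over pairs of blocks that are adjacent in $F$. So $\varphi'$ inherits (F1) and (F3) from $\varphi$. Every vertex outside $X\cup Y$ has at most one preimage under $\psi$. This gives (F2), and also $|Z'|\le|Z|$.

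Let $u\to v$ be marked for $\varphi'$. If the arc $\iota(u)\to\iota(v)$ arose by reversal, then $\psi(v)\to\psi(u)$ would be marked for $\varphi$. This would give $\varphi'(v)\Rightarrow\varphi'(u)$, which is false. So the arc was not reversed, and $\psi(u)\to\psi(v)$ is marked for $\varphi$. It follows that $(\varphi',X',Z')$ is a configuration. Its associated set is $Y'=\psi^{-1}(Y)$, and we write $N'$ for its neighborhoods.

The same observation shows that, for $u\in Y'$ with $\iota(u)=(y,r)$,
$$\iota(N'(u))\subseteq\{(x,l)\in V(G):x\in N(y),\ lr\in E(\Lambda)\}.\tag{6}$$
By (5), each $l$ accounts for at most $\Delta_j/s+b$ vertices on the right.

Call $u$ *large* if $|N'(u)|>\Delta_{j+1}$. We have
$$\Delta_{j+1}=(1-1/s)\Delta_j+sb\ge(s-1)(\Delta_j/s+b).$$
So if $u$ is large, then $\iota(N'(u))$ involves at least $s$ distinct vertices of $L$.

Suppose that some group of $Y'$ contains $\ell+1$ large vertices. Their sets $N'(u)$ are nested, and the smallest involves $s$ distinct vertices of $L$. By (6), these are adjacent to all $\ell+1$ corresponding vertices $r\in R$. Those vertices are distinct, because $r$ determines the host vertex $(\beta(r),r)$. This contradicts Theorem 3.4.

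Thus at most $2b\ell$ vertices are large. Adding them to $Z'$ yields a configuration of level $j+1$, contrary to the choice of $j$. ∎

## 7 The Complexity of $\mathrm{Dec}(\mathcal T)$

*Proof of Main Theorem 1.* If the folding width is bounded, apply Theorem 4.1. If the number of blocks is unbounded, apply Theorem 5.1. In the remaining case, apply Theorem 6.1. ∎

The following bounds make the criterion easy to use.

**Lemma 7.1 (Estimating $\rho$).**

1. *$T$ has a feedback vertex set of size at most $\rho(T)$.*
2. *If $V(T)\setminus C$ is a transitive module, then $\rho(T)\le|C|$ and $b(T)\le|C|+1$.*
3. *If both $C$ and $V(T)\setminus C$ are transitive, then $\rho(T)\le|C|$.*

*Proof.* For item 1, order the blocks arbitrarily, and let $F$ join $A<B$ when $B\Rightarrow A$. For every $F$-folding, the unmarked arcs between different preimages point forward in this order. Together with (F1), this shows that every cover is a feedback vertex set.

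For item 2, send every vertex to its own block. The same folding proves item 3 when $F$ has no edges. If $F$ has an edge $AB$, send $C$ to $A$ and all other vertices to $B$. ∎

By item 2, the tractable classes of [DHPW25] have bounded folding width.

*Proof of Corollary 1.2.* Item 1 follows from Lemma 7.1(1) and the fact that only $O_d(k^{d-1})$ non-isomorphic tournaments of order $k$ have at most $d$ blocks.

For item 2, the tournament $C_3[c,p,q]$ has three blocks, and $\rho\le c$ by Lemma 7.1(3). The tournament $C_3[p,p,p]$ has $p$ disjoint directed triangles.

For item 3, such a tournament has at most five blocks. Lemma 7.1(3) applies with $C$ consisting of one end of the reversed arc.

For item 4, let $A$ and $B$ be the first and last part. As $S$ is strongly connected, both are blocks, and there are at most $|V(S)|+2$ blocks. If $S$ splits into two transitive sets, take one of them as $C$ in Lemma 7.1(3).

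Otherwise, let $AB$ be the only edge of $F$, and let $\varphi$ be an $F$-folding. By (F2), at most $|V(S)|$ vertices are sent to blocks inside $S$. By (F1) and $\chi(S)\ge3$, some $v\in V(S)$ is among them. Applying (F3) to the arcs at $v$ shows that no vertex of $A$ is sent to $B$, and no vertex of $B$ is sent to $A$. So each of $A$ and $B$ keeps at least $p-|V(S)|$ of its own vertices, and all arcs between these two sets are marked. Hence $\rho\ge p-|V(S)|$. ∎

## 8 Tight Lower Bounds for Random Tournaments

Let $V(T)=[k]$ and $a=\lfloor k/2\rfloor$. The *sides* of $T$ are $[a]$ and $[k]\setminus[a]$. Call $\psi\colon[k]\to[k]$ a *weak endomorphism* if

- the preimage of every vertex is transitive, and
- $u\to v$ implies $\psi(u)\to\psi(v)$ whenever $\psi(u),\psi(v)$ are distinct and on the same side.

The next proof extends the union bound in [Yus25, DHPW25] to maps that may be non-injective and may ignore all arcs between the sides.

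**Lemma 8.1 (Rigidity).** *With probability $1-o(1)$, the identity is the only weak endomorphism of a random tournament of order $k$.*

*Proof.* Put $t=\lceil3\log k\rceil$. A transitive $t$-set exists with probability at most $k^t2^{-\binom t2}=o(1)$. So it suffices to consider maps whose preimages have size less than $t$. Fix such a map $\psi$ with $p\ge1$ non-fixed points.

Call a pair $\{u,v\}$ *tested* if $\psi(u),\psi(v)$ are distinct and on the same side, and $\{\psi(u),\psi(v)\}\ne\{u,v\}$.

- If $p<k/4$, each side has at least $k/4-1$ fixed points. Each non-fixed point therefore forms a tested pair with at least $k/4-2$ fixed points.
- If $p\ge k/4$, at least $p^2/4-p/2$ pairs of non-fixed points are sent to a common side. At most $pt/2$ of these pairs are collapsed, and at most $p/2$ are sent to themselves.

In both cases, there are at least $pk/20$ tested pairs for large $k$.

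Form a graph on the unordered pairs by joining each tested pair to its image. It has at least $pk/20$ non-isolated vertices, so it contains a forest with at least $pk/40$ edges. Each edge prescribes the orientation of one pair in terms of the other. On a forest, these conditions are independent and hold with probability $1/2$ each.

There are at most $k^{2p}$ maps with $p$ non-fixed points, and $\sum_{p\ge1}k^{2p}2^{-pk/40}=o(1)$. ∎

*Proof of Main Theorem 2.* Let $T$ satisfy the conclusion of Lemma 8.1, and let $G_0$ be a graph of order $n$. Replace each vertex $i$ of $T$ by the transitive set $\{i\}\times V(G_0)$. For $i,j\in[a]$, reverse the arc between $(i,x)$ and $(a+j,y)$ unless

- $i=j$ and $x=y$, or
- $i\ne j$ and $xy\in E(G_0)$.

The host has $kn$ vertices and is built in time $O(n^2)$ for fixed $k$.

A clique $x_1,\dots,x_a$ gives a copy of $T$ on the vertices $(i,x_i)$ and $(a+i,x_i)$, together with any vertex over $k$ if $k$ is odd.

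Conversely, an embedding of $T$ followed by the projection to $[k]$ is a weak endomorphism, and hence the identity. So the embedding sends each $i$ to some $(i,x_i)$ and uses no reversed arc. It follows that $x_i=x_{a+i}$ for all $i\in[a]$, and that $x_1,\dots,x_a$ form a clique. The statement under ETH follows from the lower bound for Clique. ∎
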